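# Elastic waves on one boundary patch determine an isotropic medium

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that elastic waves generated and measured on an arbitrary open part Γ of the boundary, during an arbitrary time 2T, determine both Lamé parameters and the density at every point whose shear travel time to Γ is less than T. For large T they determine the whole body, including its shape. The theorem holds for all smooth isotropic media in every dimension n ≥ 2, with no condition on the rays. The main step is a Holmgren-type theorem for the Schwartz kernel of an operator intertwining two media.

## 1. Introduction

### 1.1 Results

A *medium* is a bounded connected open set $\Omega\subset\mathbb R^n$, $n\ge2$, with smooth boundary, together with $\lambda,\mu,\rho\in C^\infty(\overline\Omega)$ such that $\rho>0$, $\mu>0$ and $n\lambda+2\mu>0$ on $\overline\Omega$. Put
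$$e(u)=\tfrac12(\nabla u+\nabla u^{\mathsf T}),\qquad \sigma(u)=\lambda(\operatorname{div}u)I+2\mu e(u),\qquad Lu=-\rho^{-1}\operatorname{div}\sigma(u).$$
The elastic wave equation $(\partial_t^2+L)u=0$ has two speeds,
$$c_S=\sqrt{\mu/\rho}\;<\;c_P=\sqrt{(\lambda+2\mu)/\rho}.$$

For an open set $O\subset\Omega$ and $X\subset\overline O$, let $d_O(x,X)$ be the infimum of the *shear length* $\int|dx|/c_S$ over paths from $x$ to $X$ that lie in $O$, except possibly for their endpoint. Write
$$O(X,T)=\{x\in O: d_O(x,X)<T\}.$$

Let $\Gamma\subset\partial\Omega$ be nonempty and open, and let $h\in C_c^\infty((0,2T)\times\Gamma;\mathbb R^n)$. Solve the wave equation with zero initial data.

- The *local Dirichlet-to-Neumann map* imposes $u=h$ on $\partial\Omega$ and returns the traction $\sigma(u)\nu$ on $(0,2T)\times\Gamma$.
- The *local Neumann-to-Dirichlet map* imposes $\sigma(u)\nu=h$ on $\partial\Omega$ and returns $u$ on $(0,2T)\times\Gamma$.

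Two media *share the patch* Γ if Γ is open in both boundaries and the two domains coincide near each point of Γ.

**Theorem 1.** *Let two media share a patch Γ, and let $T>0$. Suppose that their local Dirichlet-to-Neumann maps agree, or that their local Neumann-to-Dirichlet maps agree, on $(0,2T)\times\Gamma$. Then*
$$\Omega_1(\Gamma,T)=\Omega_2(\Gamma,T),\quad\text{and}\quad(\lambda_1,\mu_1,\rho_1)=(\lambda_2,\mu_2,\rho_2)\ \text{ on this set}.$$
*If $T>\sup_{x\in\Omega_1}d_{\Omega_1}(x,\Gamma)$, then $\Omega_1=\Omega_2$ and the media are identical.*

We deduce this from an interior version.

**Theorem 2.** *Give each of two media the homogeneous Dirichlet or the traction-free boundary condition. Let $\omega\subset\Omega_1\cap\Omega_2$ be nonempty and open. Suppose that for every $F\in C_c^\infty((0,2T)\times\omega;\mathbb R^n)$ the solutions of $\rho_j\partial_t^2u-\operatorname{div}\sigma_j(u)=F$ with zero initial data agree on $(0,2T)\times\omega$. Then $\Omega_1(\omega,T)=\Omega_2(\omega,T)$, and the three coefficients agree on this set.*

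**Corollary 3.** *Among media sharing Γ, a medium is determined by its traction-free eigenvalues together with the restrictions to Γ of a corresponding orthonormal eigenbasis of $L^2(\Omega,\rho\,dx)$.*

### 1.2 Previous results and what is new

For the scalar wave equation, the analogue of Theorem 1 follows from the boundary control method of Belishev and Belishev–Kurylev [B1, BK], combined with Tataru's unique continuation theorem [T]. That method uses the fact that finite propagation and unique continuation have the same speed. In elasticity the first is governed by $c_P$ and the second by $c_S$.

Belishev and Lasiecka [BL] proved approximate controllability in the shear region, and Belishev [B2] solved the inverse problem for a model system that decouples. Extending the method to the actual Lamé system has remained open. See [B3], the introductions of [SUV, CHKU], and recently [ISS].

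The best previous uniqueness results I know of are these.

- **Local dynamic data.** Stefanov, Uhlmann and Vasy [SUV] recover the two speeds in regions with a strictly convex foliation. Bhattacharyya [Bh] and Zhai [Z] recover the density under such conditions. Piecewise smooth speeds are treated in [CHKU], again with a foliation.
- **Static data.** On the full boundary, $\lambda,\mu$ are determined for $n=2$ (Imanuvilov–Yamamoto [IY]) and for $n=3$ (the 2026 preprints of OpenAI [O1] and Diao–Durdiev [DD]). The arbitrary-patch result [IUY] needs $\mu$ constant or nearly so. The one-patch theorem [O2] concerns a scalar equation.
- **Full dynamic data.** Rachele [R2, R3] assumed that both wave metrics are simple. In November 2026, Diao, Dong, Durdiev and Zhou [DDDZ] removed all geometric assumptions for a known domain in $\mathbb R^3$. They use the entire boundary and a time exceeding twice the shear filling time, and reduce to a full-data problem at one frequency.

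Theorem 1 removes the foliation condition from the local results for smooth media. It goes beyond the dynamic theorem of [DDDZ] in four ways:

1. The patch Γ is arbitrary.
2. Every observation time gives uniqueness in the corresponding shear region.
3. The rest of the boundary, including any cavities, is unknown and is recovered.
4. Every dimension $n\ge2$ is covered.

We assume $C^\infty$ coefficients, whereas [DDDZ] allows finite smoothness. We make no claim about stability, or about points reached within time $T$ only by pressure waves.

### 1.3 The method

Bär and Strohmaier [BS] prove unique continuation for an $L^2$ section that satisfies a spectral condition but no differential equation. They lift it to a cylinder by the functional calculus, and use finite propagation speed to spread its vanishing over a time interval. They then pass to complex time, where elliptic unique continuation applies.

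Our argument resembles this scheme, but concerns the Schwartz kernel of an operator $U$ that intertwines the two media. In place of the passage to complex time we use Tataru's theorem. The result is that the normals to the support of the kernel are characteristic (Lemma 8). Finite propagation enters that lemma only qualitatively, so the gap between the speeds does no harm.

Let $R(s)$ be the largest distance by which $U$ moves supports, up to depth $s$ beyond the region where the media are known to agree. Let $E(s)$ be the largest discrepancy between their speeds up to that depth. Lemma 8 gives $R(s)\le C\int_0^s(E+R)$. The fact that $U$ fixes rigid motions gives $E\le CR$. Hence both vanish.

Section 3 uses the standard Blagoveshchenskii identity and controllability argument; compare [BL, DDDZ]. Expressing uniqueness through normals to supports follows [H, §§8.5–8.6], and the barrier arguments are borrowed from the theory of viscosity solutions. To my recollection, low moments of a transfer operator between two media also appear in [O2]; no result of that paper is used. Lemma 9 is due to Rachele [R1] for $n=3$.

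## 2. Tools

Let $\mathcal H=L^2(\Omega,\rho\,dx;\mathbb R^n)$, and let $L^2(X)\subset\mathcal H$ be the subspace of fields vanishing outside $X$. Let $A\ge0$ be the Dirichlet or traction-free realization of $L$, and put
$$W(t)=\cos(t\sqrt A).$$
By elliptic regularity, elements of $\bigcap_kD(A^k)$ are smooth on $\overline\Omega$ and satisfy the boundary condition. A weak solution of the wave equation that is smooth in $t$ with values in $L^2$ is smooth in the interior, because $L^ku=(-\partial_t^2)^ku$.

We use two known facts. The first follows from the local energy estimate.

**(FS)** *If $c_+\ge c_P$ on $\overline\Omega$, then $\operatorname{supp}W(t)f$ lies within Euclidean distance $c_+|t|$ of $\operatorname{supp}f$.*

**(UC)** *Let $u$ be a smooth solution of $(\partial_t^2+L)u=0$ in an open subset of $\mathbb R\times\Omega$, and let Φ be a smooth real function. If $\Phi|_{\operatorname{supp}u}$ has a local extremum at a point, then at that point*
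$$|\partial_t\Phi|=c_a|\nabla_x\Phi|\quad\text{for some }a\in\{P,S\}.$$

This is the extension of Tataru's theorem due to Eller, Isakov, Nakamura and Tataru [EINT]; see also [HLLO, Proposition 2.2 and Lemma 2.3]. The cited result gives unique continuation for systems with diagonal principal part $\partial_t^2-v_i(x)^2\Delta$ and time-independent first-order coupling. It holds across any smooth hypersurface that is noncharacteristic for each of the scalar operators.

The Lamé system has this form in every dimension. With $v=\operatorname{div}u$ and $w_{ij}=\partial_ju_i-\partial_iu_j$, it reads
$$\partial_t^2u_i=c_P^2\partial_iv+c_S^2\sum_j\partial_jw_{ij}+\rho^{-1}\Big(2\nabla\mu\cdot\nabla u_i+v\,\partial_i\lambda-\sum_jw_{ij}\partial_j\mu\Big).$$
Here $\sum_j\partial_jw_{ij}=\Delta u_i-\partial_iv$. Taking divergence and curl shows that $(\partial_t^2-c_S^2\Delta)u$, $(\partial_t^2-c_P^2\Delta)v$ and $(\partial_t^2-c_S^2\Delta)w$ are of first order in $(u,v,w)$.

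The following consequence is standard.

**Lemma 4.** *Let $X\subset O\subset\Omega$ be open sets. If $u\in C((-T,T);L^2(O))$ solves the wave equation weakly and vanishes on $(-T,T)\times X$, then $u(0)=0$ on $O(X,T)$.*

*Proof.* Mollifying in $t$ loses arbitrarily little of $T$, so we may assume that $u$ is smooth. Suppose that $\overline{B(z,r)}\subset O$, that $c_S>c>0$ on this ball, and that $\operatorname{supp}u$ misses $(-\tau,\tau)\times\{z\}$, where $\tau\le T$. We claim that it misses
$$\{|t|+|x-z|/c<\tau,\ |x-z|<r\}.$$
By time translation it suffices to treat $\tau\le r/c$. If the claim failed, then for small $\varepsilon>0$ the function $\Phi=\sqrt{t^2+\varepsilon^2}+|x-z|/c$ would attain a minimum smaller than τ on $\operatorname{supp}u$. At the minimum $x\ne z$, and $|\partial_t\Phi|<1<c_S|\nabla_x\Phi|$. This contradicts (UC).

Now apply the claim successively along a fine subdivision of a path of shear length less than $T$. ∎

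## 3. The intertwining operator

In Sections 3–6 we assume the hypotheses of Theorem 2.

By Duhamel's formula, $W_1(t)\rho_1^{-1}f=W_2(t)\rho_2^{-1}f$ on ω for $f\in C_c^\infty(\omega)$ and $|t|<2T$. Setting $t=0$ gives $\rho_1=\rho_2$ on ω. Hence
$$W_1(t)f=W_2(t)f\ \text{ on }\omega\qquad(f\in L^2(\omega),\ |t|<2T).\tag{1}$$
Differentiating twice at $t=0$ gives $L_1=L_2$ on ω, so all three coefficients agree there.

From now on, $O$ is the largest open subset of $\Omega_1\cap\Omega_2$ on which the three coefficients agree. It contains ω.

**Lemma 5.** *There is a bounded operator $U:\mathcal H_1\to\mathcal H_2$ with the following properties.*

*(a) If $0<\tau<T$, $f\in L^2(\Omega_1(\omega,\tau))$ and $|t|<T-\tau$, then $UW_1(t)f=W_2(t)Uf$.*

*(b) For all $f\in\mathcal H_1$ and $g\in\mathcal H_2$, we have $Uf=f$ and $U^*g=g$ on $O(\omega,T)$.*

*(c) If $f\in C_c^\infty(\Omega_1(\omega,T))$, then $Uf\in\bigcap_kD(A_2^k)$ and $L_2Uf=UL_1f$.*

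*Proof.* Let $\mathcal R_j(\tau)$ be the closed span of the vectors $W_j(t)f$ with $f\in L^2(\omega)$ and $|t|<\tau$. If $v\perp\mathcal R_j(\tau)$, then $W_j(t)v=0$ on ω for $|t|<\tau$. Lemma 4 therefore gives
$$L^2(\Omega_j(\omega,\tau))\subset\mathcal R_j(\tau).$$

By (1) and the identity $2W_j(t)W_j(s)=W_j(t+s)+W_j(t-s)$, the assignment
$$W_1(t)f\longmapsto W_2(t)f\qquad(f\in L^2(\omega),\ |t|<T)$$
preserves inner products. It extends to a unitary map $\mathcal R_1(T)\to\mathcal R_2(T)$. Let $U$ be this map, extended by zero on the orthogonal complement. The same cosine identity proves the relation in (a) on the generators of $\mathcal R_1(\tau)$, and (a) follows.

For $f\in\mathcal H_1$, $f_0\in L^2(\omega)$ and $|t|<T$, we have
$$\langle W_2(t)Uf,f_0\rangle_2=\langle f,U^*W_2(t)f_0\rangle_1=\langle W_1(t)f,f_0\rangle_1 .$$
Thus $W_2(t)Uf-W_1(t)f$ vanishes on $(-T,T)\times\omega$. It solves the common wave equation in $O$, so Lemma 4 gives the first part of (b). The second part is symmetric.

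For $f$ as in (c), property (a) shows that $2t^{-2}(I-W_2(t))Uf\to UL_1f$ as $t\to0$. Pairing with $D(A_2)$ and using self-adjointness gives $Uf\in D(A_2)$ and $A_2Uf=UL_1f$. Iteration proves (c). ∎

The main point is the following continuation statement.

**Proposition 6.** *Let $B\subset O(\omega,T)$ be an open ball with $\overline B\subset\Omega_1(\omega,T)\cap\Omega_2$. Then $\overline B\subset O$.*

We prove it in Sections 4 and 5.

## 4. A Holmgren theorem for the kernel of U

Fix a larger concentric ball $G$ with $\overline G\subset\Omega_1(\omega,T)\cap\Omega_2$. By Lemma 5(a) and duality, there is $t_0>0$ such that for $|t|<t_0$,
$$\begin{aligned}W_2(t)Uf&=UW_1(t)f&&(f\in L^2(G)),\\ U^*W_2(t)g&=W_1(t)U^*g\ \text{ on }G&&(g\in\mathcal H_2).\end{aligned}\tag{2}$$

Let $\Sigma\subset G\times G$ be the support of the Schwartz kernel of $U$. Thus $(x,y)\notin\Sigma$ means that there are neighbourhoods $X\ni x$ and $Y\ni y$ such that $Uf=0$ on $X$ for all $f\in L^2(Y)$. By Lemma 5(b), Σ contains the diagonal over $B$, and
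$$(x,y)\in\Sigma,\ x\ne y\quad\Longrightarrow\quad x\notin B\ \text{ and }\ y\notin B.\tag{3}$$

**Lemma 7.** *There is a constant $C_0$ such that $|x-y|\le C_0\operatorname{dist}(x,B)$ on Σ.*

*Proof.* Let $0<c_-<c_+$ bound all the speeds. Suppose that $x,y\in G$ and $|x-y|>C_0\operatorname{dist}(x,B)$. Choose $z\in B$ with $|x-z|<|x-y|/C_0$, and put $\tau=|x-y|/(C_0c_-)$. If $C_0$ is large enough, independently of $x$ and $y$, then $\tau<t_0$ and $c_+\tau<|y-z|$.

Let $f$ be supported close to $y$. By (2), Lemma 5(b) and (FS),
$$W_2(t)Uf=UW_1(t)f=W_1(t)f=0\quad\text{near }z,\qquad|t|<\tau .$$
The segment from $z$ to $x$ has shear length less than τ. By Lemma 4, $Uf$ vanishes on a neighbourhood of $x$ that does not depend on $f$. Hence $(x,y)\notin\Sigma$. ∎

**Lemma 8.** *If ψ is smooth and $\psi|_\Sigma$ has a local maximum at $(x_0,y_0)$, then for some $a,b\in\{P,S\}$,*
$$c_{2,b}(x_0)\,|\nabla_x\psi(x_0,y_0)|=c_{1,a}(y_0)\,|\nabla_y\psi(x_0,y_0)|.$$

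*Proof.* Let $\widehat\Sigma\subset(-t_0,t_0)\times G\times G$ be the support of the kernel of $W_2(t)U$, viewed as a distribution in $(t,x,y)$. Then
$$\widehat\Sigma\cap\{t=0\}=\{0\}\times\Sigma.\tag{4}$$
The inclusion ⊂ follows from (FS), and the reverse inclusion from continuity in $t$.

We claim that if a smooth function $\Psi(t,x,y)$ has a local maximum on $\widehat\Sigma$, then at that point
$$|\partial_t\Psi|=c_{2,b}(x)|\nabla_x\Psi|\quad\text{and}\quad|\partial_t\Psi|=c_{1,a}(y)|\nabla_y\Psi|\tag{5}$$
for some $a$ and $b$.

Write $p=(t,x)$, and call the maximum point $(p_*,y_*)$. Subtracting a constant and $|p-p_*|^2$ does not change the differential there. So we may assume that $\Psi(p_*,y_*)=0$ and that $\Psi\le-|p-p_*|^2$ on $\widehat\Sigma$ nearby.

Suppose that the first equality in (5) fails for both $b$. Put $\Phi(p)=\Psi(p,y_*)$. Choose a small closed ball $D$ about $p_*$, of radius $r$, on which $|\partial_t\Phi|\neq c_{2,b}|\nabla_x\Phi|$ for both $b$. Then choose a small neighbourhood $Y$ of $y_*$ such that $|\Psi-\Phi|<r^2/3$ on $D\times Y$.

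For $f\in C_c^\infty(Y)$, the field $u=W_2(t)Uf$ is a smooth solution for medium 2. Each $p\in D\cap\operatorname{supp}u$ satisfies $(p,y)\in\widehat\Sigma$ for some $y\in Y$. Hence $\Phi\le-2r^2/3$ on $\partial D\cap\operatorname{supp}u$. By (UC), the maximum of Φ on $D\cap\operatorname{supp}u$ cannot be attained in the interior of $D$.

So $u$ vanishes on $D\cap\{\Phi>-r^2/3\}$, a neighbourhood of $p_*$ independent of $f$. This contradicts $(p_*,y_*)\in\widehat\Sigma$.

The second equality in (5) follows in the same way, with $x$ and $y$ interchanged. Indeed, by (2), $U^*W_2(t)g$ is a smooth solution for medium 1 in $(-t_0,t_0)\times G$ whenever $g\in C_c^\infty(G)$. This proves the claim.

Finally, subtract $|(x,y)-(x_0,y_0)|^2$ from ψ. Then $(x_0,y_0)$ is its only maximum point on $\Sigma\cap N$, for some compact neighbourhood $N$. Let $(t_k,x_k,y_k)$ maximize $\psi-kt^2$ on $\widehat\Sigma\cap([-t_0/2,t_0/2]\times N)$.

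The maximum value is at least $\psi(x_0,y_0)$, so $t_k\to0$. By (4), $(x_k,y_k)\to(x_0,y_0)$. For large $k$ these points are therefore local maxima on $\widehat\Sigma$. Apply (5), and pass to the limit along a subsequence on which $a$ and $b$ are constant. ∎

## 5. Proof of Proposition 6

Fix a point of $\partial B$. After a rigid motion and a dilation of space and time, this point is $0$ and $B=B(-e_n,1)$. We must show that $0\in O$. Put
$$\phi(x)=x_n+|x|^2,\qquad D_s=\{\phi<s\}.$$
The set $D_s$ is the ball with centre $-e_n/2$ and radius $\sqrt{1/4+s}$. We have $D_0\subset B$, and $0\in D_s$ for $s>0$. For $x\notin B$,
$$\phi(x)\ge|x|^2/2,\qquad \phi(x)\ge\operatorname{dist}(x,B).$$

Throughout this section $s>0$ is small. By Lemma 7, the set $\Sigma_s=\{(x,y)\in\Sigma:\phi(x)\le s\}$ is compact. By (3) and Lemma 7, each of its points with $x\ne y$ satisfies
$$\phi(x)>0,\qquad\phi(y)\ge0,\qquad|x|\le\sqrt{2s},\qquad|x-y|\le C_0s.\tag{6}$$
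Define
$$H(s,\xi)=\max_{\Sigma_s}\,(y-x)\cdot\xi,\qquad R(s)=\max_{\Sigma_s}|y-x|,\qquad E(s)=\max_{a\in\{P,S\}}\max_{\overline{D_s}}|c_{1,a}-c_{2,a}| .$$
These functions are nonnegative and nondecreasing in $s$. Also $R(s)\le C_0s$, and $E(s)\to0$ as $s\to0$.

**Barrier principle.** *Let $|\xi|=1$. Let θ be smooth and increasing on a small interval $[0,s_1]$, with $\theta(0)=0$ and $\theta(s_1)\ge H(s_1,\xi)$. Suppose that $H(s,\xi)>\theta(s)$ for some $s\in(0,s_1)$. Then there are $(x,y)\in\Sigma_{s_1}$ with $x\neq y$, and $a,b\in\{P,S\}$, such that*
$$|\xi+m\nabla\phi(x)|=\frac{c_{1,a}(y)}{c_{2,b}(x)}\tag{7}$$
*with $m=\theta'(\phi(x))$.*

Indeed, $\psi=(y-x)\cdot\xi-\theta(\phi(x))$ has a positive maximum on $\Sigma\cap\{0\le\phi(x)\le s_1\}$. It is nonpositive on the parts where $\phi(x)=0$ or $\phi(x)=s_1$. So the maximum is a local maximum on Σ, and Lemma 8 gives (7).

### Step 1: R(s) = o(s)

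Set
$$K(\xi)=\limsup_{s\to0}H(s,\xi)/s .$$
This function is finite, nonnegative and convex on $\mathbb R^n$, hence continuous. By (6), at off-diagonal points of $\Sigma_s$,
$$x_n-y_n=\phi(x)-\phi(y)+|y|^2-|x|^2\le s+Cs^{3/2}.$$
Therefore
$$K(-e_n)\le1.\tag{8}$$

Let $\kappa=c_P(0)/c_S(0)>1$, which is the same for both media. We claim that
$$|\xi|=1,\ K(\xi)>0\quad\Longrightarrow\quad|\xi+K(\xi)e_n|\in\{\kappa^{-1},1,\kappa\}.\tag{9}$$
Given $0<\varepsilon<K(\xi)$, choose a small $s_1<\varepsilon$ with $H(s_1,\xi)\le(K(\xi)+\varepsilon)s_1$. Take
$$\theta(s)=(K(\xi)-\varepsilon)s+2\varepsilon s^2/s_1 .$$
By the definition of $K$, we have $H(s,\xi)>\theta(s)$ for some small $s$. The barrier principle gives (7) with $|m-K(\xi)|\le3\varepsilon$. As $\varepsilon\to0$, the points $x,y$ tend to $0$ by (6), and $\nabla\phi(x)\to e_n$. This proves (9).

Suppose that $\{K>0\}\cap S^{n-1}$ is nonempty, and let $\mathcal C$ be one of its components. By (9) and continuity, $q=|\xi+K(\xi)e_n|$ is constant on $\overline{\mathcal C}$.

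If $\mathcal C=S^{n-1}$, then $\xi=e_n$ gives $q>1$, whereas $\xi=-e_n$ and (8) give $q<1$. So $\mathcal C\neq S^{n-1}$.

Since $n\ge2$, the sphere is connected, so $\mathcal C$ has boundary points. At these $K=0$. Hence $q=1$, which means that $K(\xi)=-2\xi_n$ on $\overline{\mathcal C}$. It follows that $\mathcal C\subset\{\xi_n<0\}$ and $\partial\mathcal C\subset\{\xi_n=0\}$. Thus $\mathcal C$ is the whole open lower hemisphere and $K(-e_n)=2$, contrary to (8).

Therefore $K\equiv0$, and $R(s)=o(s)$.

### Step 2: the speeds control the support

We prove that for small $s$,
$$R(s)\le C\int_0^s\big(E(s')+R(s')\big)\,ds'.\tag{10}$$

Let Ξ consist of the unit vectors $\pm e_n$ and $\pm(e_n+e_i)/\sqrt2$ for $i<n$. Then $R(s)\le C\max_{\xi\in\Xi}H(s,\xi)$.

Choose $m_0\in(0,1/12]$ and $s_1>0$ so small that the following hold for all $\xi\in\Xi$, all $0\le m\le m_0$, and all off-diagonal $(x,y)\in\Sigma_{s_1}$:

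- $|\xi\cdot\nabla\phi(x)|\ge2/3$ and $|\nabla\phi(x)|\le2$;
- equation (7) can hold only with $a=b$.

The second condition can be met because the left side of (7) is close to $1$, while for $a\ne b$ the right side is close to $\kappa^{\pm1}$.

For such $\xi,m,x,y$, equation (7) implies
$$m\le m\left(\tfrac43-4m\right)\le\Big||\xi+m\nabla\phi(x)|^2-1\Big|=\left|\frac{c_{1,a}(y)^2}{c_{2,a}(x)^2}-1\right|\le M(\phi(x)),\tag{11}$$
where $M=C_1(E+R)$ and $C_1$ depends only on the media. By Step 1 we may decrease $s_1$ so that $M(s_1)<m_0$ and $R(s_1)\le m_0s_1/4$.

Let $g:[0,s_1]\to(0,m_0]$ be smooth, with $g>M$ everywhere and $g=m_0$ on $[3s_1/4,s_1]$. Then $\theta(s)=\int_0^sg$ satisfies $\theta(s_1)\ge H(s_1,\xi)$. By (11), the conclusion of the barrier principle is impossible. Hence $H(s,\xi)\le\int_0^sg$ for $s\le s_1$.

Since $M$ is monotone, such functions $g$ approximate $M$ in $L^1(0,s_1/2)$. This proves (10) for $s\le s_1/2$.

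### Step 3: the support controls the coefficients

Call a smooth function $v$, defined near $\overline{D_0}$, *negligible* if for every $j$ there is a constant $C_j$ such that
$$\|v\|_{C^j(\overline{D_s})}\le C_jR(s)\quad\text{for all small }s>0.$$
Sums, derivatives and smooth multiples of negligible functions are negligible. We show that all coefficients of $L_2-L_1$ are negligible.

**Rigid motions.** Fix a small $s_2>0$. Choose $\chi\in C_c^\infty(G)$ equal to $1$ near the projection of $\Sigma_{s_2}$ to the $y$ variable. For $f\in C^\infty(\overline G;\mathbb R^n)$ set
$$\mathcal Tf=U(\chi f)|_{D_{s_2}} .$$
By Lemma 5, $\mathcal Tf$ is smooth on $\overline{D_{s_2}}$ and equals $f$ on $D_0$. Since $U[L_1,\chi]f$ vanishes on $D_{s_2}$,
$$L_2\mathcal Tf=\mathcal TL_1f.\tag{12}$$

Let $p$ be an infinitesimal rigid motion, that is, an affine field with $e(p)=0$. Then $L_1p=L_2p=0$. So $\mathcal Tp-p$ is a time-independent solution for medium 2 that vanishes on $D_0$. Lemma 4 gives $\mathcal Tp=p$.

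Define smooth matrix functions $Z_k$, a differential operator $Z$, and a remainder $\mathcal E$ by
$$Z_k(x)v=\mathcal T(y\mapsto y_kv)(x)-x_kv\quad(v\in\mathbb R^n),$$
$$Z=\sum_kZ_k\partial_k,\qquad \mathcal Ef=\mathcal Tf-f-Zf .$$
Since $\mathcal T$ fixes constants, $\mathcal E$ annihilates all affine fields. Since $\mathcal T$ fixes the rotations $y_ke_j-y_je_k$,
$$Z_ke_j=Z_je_k.\tag{13}$$

**The remainder $\mathcal Ef$ is negligible for each fixed $f$.** Let $r>R(s)$ be small. Cover $D_s$ by the cubes $Q$ of a grid of side $r$ that meet it. Let $Q^*\subset G$ be the concentric cube of side $3r$. By the definition of $R(s)$, we have $\mathcal Tf=U(1_{Q^*}\chi f)$ on $Q\cap D_s$. Hence
$$\|\mathcal Tf\|_{L^2(Q\cap D_s)}\le C\|f\|_{L^2(Q^*)}.\tag{14}$$

Let $z$ be the centre of $Q$. Then $Z_kv=\mathcal T((y_k-z_k)v)-(x_k-z_k)v$, so (14) gives
$$\|Z_k\|_{L^2(Q\cap D_s)}\le Cr|Q|^{1/2}.$$
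Let $p$ be the first-order Taylor polynomial of $f$ at $z$. On $Q^*$ we have $|f-p|\le C_fr^2$ and $|\nabla(f-p)|\le C_fr$. Since $\mathcal Ef=\mathcal E(f-p)$, we get
$$\|\mathcal Ef\|_{L^2(Q\cap D_s)}\le C_fr^2|Q|^{1/2}.$$
Summing the squares and letting $r\downarrow R(s)$ yields $\|\mathcal Ef\|_{L^2(D_s)}\le C_fR(s)^2$.

The function $\mathcal Ef$ is smooth and does not depend on $s$. The balls $D_s$ have radius close to $1/2$, so their interpolation and Sobolev constants are uniform. Thus for every $l$,
$$\|\mathcal Ef\|_{H^l(D_s)}\le C\|\mathcal Ef\|_{L^2(D_s)}^{1/2}\|\mathcal Ef\|_{H^{2l}(D_s)}^{1/2}\le C_{f,l}R(s).$$
By Sobolev embedding, $\mathcal Ef$ is negligible.

**The coefficients of $Z$ are negligible.** Consider the differential operator
$$\mathcal P=L_2(I+Z)-(I+Z)L_1,$$
of order at most three. By (12), $\mathcal Pf=\mathcal EL_1f-L_2\mathcal Ef$ is negligible for every $f$. Apply this to monomial fields of degrees $0,1,2,3$ in turn. It follows that all coefficients of $\mathcal P$ are negligible.

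Up to sign, the third-order coefficients of $\mathcal P$ are those of the cubic matrix polynomial
$$\ell_2(x,\xi)Z(x,\xi)-Z(x,\xi)\ell_1(x,\xi),\tag{15}$$
where
$$Z(x,\xi)=\sum_k\xi_kZ_k(x),\qquad \ell_j(x,\xi)=c_{j,S}^2|\xi|^2I+(c_{j,P}^2-c_{j,S}^2)\,\xi\xi^{\mathsf T}.$$
For fixed $x$, regard (15) as a linear function of the tuple $(Z_k)$, on the finite-dimensional space defined by (13). We claim that this linear map is injective for $x\in\overline{D_0}$.

At such a point $\ell_1=\ell_2$ and $c_P\ne c_S$. If (15) vanishes, then $Z(\xi)$ commutes with $\xi\xi^{\mathsf T}$. So both $Z(\xi)\xi$ and $Z(\xi)^{\mathsf T}\xi$ are parallel to ξ.

The quadratic field $V(\xi)=Z(\xi)\xi$ therefore satisfies $\xi_iV_j=\xi_jV_i$. As $n\geq2$, this shows that $\xi_i$ divides $V_i$, and that $V(\xi)=(b\cdot\xi)\xi$ for some vector $b$. By (13), $Z(\xi)v$ is symmetric in ξ and $v$. Polarization gives
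$$2Z(\xi)=(b\cdot\xi)I+\xi b^{\mathsf T},\qquad 2Z(\xi)^{\mathsf T}\xi=(b\cdot\xi)\xi+|\xi|^2b .$$
Thus $b$ is parallel to every nonzero ξ. Hence $b=0$ and $Z=0$, which proves the claim.

The linear map consequently has a left inverse that is smooth in $x$ near $\overline{D_0}$. Since the coefficients of (15) are negligible, so are the $Z_k$. Therefore
$$L_2-L_1=\mathcal P-(L_2Z-ZL_1)$$
has negligible coefficients. In particular,
$$E(s)\le CR(s).\tag{16}$$

### Step 4: conclusion

By (10), (16) and Gronwall's inequality, $R(s)=0$ for small $s$. Step 3 then gives $L_1=L_2$ on $D_s$. In particular, both speeds agree there.

For a constant symmetric trace-free matrix $S$, we have $L_j(Sx)=-2S\nabla\mu_j/\rho_j$. Such matrices have no common null vector, so $\nabla\mu_1/\rho_1=\nabla\mu_2/\rho_2$. Dividing by $c_S^2$ gives $\nabla\log\mu_1=\nabla\log\mu_2$.

Since $\mu_1=\mu_2$ on $D_0$, the same holds on $D_s$. The speeds now give $\rho_1=\rho_2$ and $\lambda_1=\lambda_2$ on $D_s$. Hence $0\in O$. ∎

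## 6. Proof of Theorem 2

Let $\gamma:[0,1]\to\Omega_1$ start in ω and have shear length $\ell<T$ in medium 1. Choose $\varepsilon>0$ so small that the balls $B_s=B(\gamma(s),\varepsilon)$ satisfy
$$B_0\subset\omega,\qquad\overline{B_s}\subset\Omega_1,\qquad \ell+\varepsilon/\min c_{1,S}<T .$$
Let $s_*$ be the supremum of those $s\in[0,1]$ for which $B_{s'}\subset O$ whenever $s'\le s$. Since the balls are open, $B_s\subset O$ for all $s\le s_*$. Thus $B=B_{s_*}$ satisfies $B\subset O(\omega,T)$ and $\overline B\subset\Omega_1(\omega,T)$.

We check that $\overline B\subset\Omega_2$. Otherwise there is a point $x_0\in\partial B\cap\partial\Omega_2$. Let $f\in C_c^\infty(\Omega_1(\omega,T))$. By Lemma 5, $Uf$ is smooth on $\overline{\Omega_2}$, satisfies the boundary condition of medium 2, and equals $f$ on $B$. By continuity, $f$ satisfies that boundary condition at $x_0$. This is impossible, since the value and first derivatives of $f$ at $x_0$ are arbitrary.

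Proposition 6 now gives $\overline B\subset O$, which forces $s_*=1$. Thus γ lies in $O$, and
$$\Omega_1(\omega,T)\subset O(\omega,T)\subset\Omega_2(\omega,T).$$
Interchanging the media completes the proof. ∎

## 7. Boundary data

**Lemma 9.** *Under the hypotheses of Theorem 1, the coefficients of the two media agree to infinite order on Γ.*

*Proof.* Let $d$ be the Euclidean distance to the boundary. Suppose inductively that near Γ,
$$(\lambda_1-\lambda_2,\ \mu_1-\mu_2,\ \rho_1-\rho_2)=d^k(a,b,c)$$
with smooth $a,b,c$. This is trivial for $k=0$. It suffices to show that $a,b,c$ vanish at each $z\in\Gamma$.

Take a small vector η tangent to Γ at $z$. Near $z$, solve the eikonal equations
$$c_{j,P}|\nabla\varphi_j|=1,\qquad\varphi_j|_\Gamma=\eta\cdot x,\qquad\partial_d\varphi_1>0>\partial_d\varphi_2 .$$
Put $p_j=\nabla\varphi_j$. Fix a small $t_*\in(0,T)$, and a real cutoff α on $\mathbb R\times\Gamma$ supported very near $(t_*,z)$.

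We use the standard geometric optics construction for pressure waves (see [R2, SUV]). For a large parameter τ, it gives fields
$$v_1=e^{i\tau(\varphi_1-t)}\big(\alpha_1p_1+O(\tau^{-1})\big),\qquad v_2=e^{-i\tau(\varphi_2-t)}\big(\alpha_2p_2+O(\tau^{-1})\big),$$
with $\alpha_j=\alpha$ on the boundary. They solve the respective wave equations for $0\le t\le2t_*$, up to errors $O(\tau^{-\infty})$. These bounds hold with all derivatives.

In this construction the transverse part of each amplitude is a differential expression in the preceding amplitudes. The longitudinal part solves a transport equation along the rays $\dot x=c_{j,P}^2p_j$. Thus the construction works in every dimension, and $v_j$ is supported on the rays through $\operatorname{supp}\alpha$.

In particular, both fields stay near $z$. The field $v_1$ vanishes near $t=0$, and $v_2$ vanishes near $t=2t_*$. Their traces $h_j$ and tractions $g_j=\sigma_j(v_j)\nu$ are supported in $\operatorname{supp}\alpha$.

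Use $h_1$ or $g_1$ as input, according to the map being measured. By energy estimates and elliptic regularity, the exact solution in medium 1 is $v_1+O(\tau^{-\infty})$. The exact solution $w$ in medium 2 therefore has displacement and traction $(h_1,g_1)+O(\tau^{-\infty})$ on Γ. It grows at most polynomially in τ. Put
$$Q_j(u,v)=\int_0^{2t_*}\!\!\int_{\Omega_j}\big(\sigma_j(u):e(v)-\rho_j\,\partial_tu\cdot\partial_tv\big)\,dx\,dt .$$
Green's formula gives, modulo $O(\tau^{-\infty})$,
$$Q_1(v_1,v_2)\equiv\iint g_1\cdot h_2\equiv Q_2(w,v_2)\equiv\iint h_1\cdot g_2\equiv Q_2(v_1,v_2).$$

The integrand of $(Q_1-Q_2)(v_1,v_2)$ is $\tau^2e^{i\tau(\varphi_1-\varphi_2)}d^k\big(\alpha_1\alpha_2J+O(\tau^{-1})\big)$, where
$$J=a|p_1|^2|p_2|^2+2b\,(p_1\cdot p_2)^2-c\,p_1\cdot p_2 .$$
The phase vanishes on Γ and has positive $d$-derivative. Integration by parts in $d$ yields
$$(Q_1-Q_2)(v_1,v_2)=i^{k+1}k!\,\tau^{1-k}\iint\frac{\alpha^2J}{(\partial_d\varphi_1-\partial_d\varphi_2)^{k+1}}\,dS\,dt+O(\tau^{-k}).$$
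Since α is arbitrary, $J(z)=0$.

At $z$, the lengths $|p_j|=1/c_{j,P}$ do not depend on η. On the other hand,
$$p_1\cdot p_2=|\eta|^2-\big(c_{1,P}^{-2}-|\eta|^2\big)^{1/2}\big(c_{2,P}^{-2}-|\eta|^2\big)^{1/2}$$
is strictly increasing in $|\eta|$. So $J(z)$, as a quadratic polynomial in $p_1\cdot p_2$, vanishes on an interval. Hence $a(z)=b(z)=c(z)=0$. ∎

**Proof of Theorem 1.** Let $x\in\Omega_1(\Gamma,T)$, and choose $z\in\Gamma$ with $d_{\Omega_1}(x,\{z\})<T$. Take a small nonnegative $\beta\in C_c^\infty(\Gamma)$, supported near $z$, with $\beta(z)>0$. Put
$$\Gamma_0=\{\beta>0\},\qquad\omega=\{y+s\nu(y):y\in\Gamma_0,\ 0<s<\beta(y)\},\qquad\widetilde\Omega_j=\Omega_j\cup\Gamma_0\cup\omega .$$
Extend the coefficients of medium 1 smoothly to $\overline\omega$, and use the same values there for medium 2. By Lemma 9, this defines two smooth media. Give both the Dirichlet condition if the Dirichlet-to-Neumann maps agree, and the traction-free condition otherwise.

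Let $u_1$ be the solution in $\widetilde\Omega_1$ with source $F\in C_c^\infty((0,2T)\times\omega)$. Its restriction to $\Omega_1$ is generated by a smooth boundary input that vanishes near $t=0$ and outside $\overline{\Gamma_0}$. By causality, the equality of the boundary maps extends to this input.

So the solution $u_2$ in $\Omega_2$ with the same input has the same displacement and traction on Γ as $u_1$. Gluing $u_2$ to $u_1|_\omega$ gives the finite-energy solution in $\widetilde\Omega_2$ with source $F$. Theorem 2 therefore applies to the extended media.

We obtain $x\in\widetilde\Omega_1(\omega,T)=\widetilde\Omega_2(\omega,T)$, and the coefficients agree at $x$. Since $x\notin\omega\cup\Gamma_0$, we have $x\in\Omega_2$. A path in $\widetilde\Omega_2$ from $x$ to ω first leaves $\Omega_2$ through $\Gamma_0$, so $x\in\Omega_2(\Gamma,T)$. Interchanging the media proves the first assertion.

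For the second assertion, choose $T'<T$ with $\Omega_1(\Gamma,T')=\Omega_1$. Applying the first assertion with $T'$ and with $T$ gives
$$\Omega_1=\Omega_2(\Gamma,T')=\Omega_2(\Gamma,T).$$
Since $d_{\Omega_2}(\cdot,\Gamma)$ is continuous, this set is both open and closed in $\Omega_2$. By connectedness it equals $\Omega_2$. ∎

**Proof of Corollary 3.** Let $\zeta_k^2$ be the eigenvalues and $w_k$ the eigenfields. The solution with traction $h$ is
$$u(t)=\sum_kw_k\int_0^t\frac{\sin\zeta_k(t-s)}{\zeta_k}\int_\Gamma h(s)\cdot w_k\,dS\,ds ,$$
where the quotient means $t-s$ when $\zeta_k=0$. The series converges in the form domain $H^1(\Omega)$, so traces may be taken termwise. The spectral data thus determine the local Neumann-to-Dirichlet map for every $T$, and Theorem 1 applies. ∎
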